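\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title[Big Cohen-Macaulay algebras from Witt coordinates]
{An elementary construction of big Cohen-Macaulay algebras from Witt coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{13A35, 13C14, 13D22, 13F35}
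\keywords{Big Cohen-Macaulay algebra, direct summand theorem, perfect ring, Witt vectors.}

\begin{abstract}
We give a short proof that a module-finite extension of a regular local ring $R$ of residue characteristic $p>0$ maps to a faithfully flat $R$-algebra. In mixed characteristic, this is due to Shimomoto for extensions that are \'etale away from $p$, and to Andr\'e in general. The proof uses textbook commutative algebra and the formula for multiplication by $p$ on Witt vectors. It needs neither almost ring theory nor any theorem on perfectoid rings or prisms.
\end{abstract}

\maketitle

\section{Introduction}

Many of the homological conjectures surveyed in \cite{Ho} are consequences of a single existence statement.

\begin{conjecture}[Hochster]
\label{conj}
Every Noetherian local ring has a balanced big Cohen-Macaulay algebra.
\end{conjecture}

Hochster and Huneke proved this for rings containing a field \cite{HH}. In mixed characteristic, Shimomoto \cite{Sh1} constructed such algebras for torsion free module-finite extensions $R \to S$, where $R$ is regular local and $S[\frac{1}{p}]$ is \'etale over $R[\frac{1}{p}]$. His tools were the almost purity theorem and Hochster's algebra modifications. Andr\'e then settled the conjecture with perfectoid spaces \cite{An1}. Our purpose is to give an elementary proof of Shimomoto's theorem.

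We may take $R$ to be complete of dimension $d$, with perfect residue field $k$. Call an algebra $C$ over $k[[t_1,\ldots,t_d]]$ \textit{admissible} if it is perfect, faithfully flat and $(t_1,\ldots,t_d)$-adically separated. Cohen's structure theorem provides a Witt vector $\xi$ such that $C^\sharp=\W(C)/\xi\W(C)$ is an $R$-algebra whose completion is faithfully flat. Two facts about these algebras carry the argument.

\begin{enumerate}
\item[$\bullet$]
A nonconstant monic polynomial over $C^\sharp$ acquires a root after $C$ is mapped to another admissible algebra (Proposition \ref{roots}).

\item[$\bullet$]
If $ab=0$ in $C^\sharp$, then $a$ or $b$ becomes zero after $C$ is mapped to another admissible algebra (Proposition \ref{zerodivisors}).
\end{enumerate}

By the first fact we can split a monic polynomial that vanishes on generators of $S$. By the second we can make its roots generate a domain, and that domain receives a map from $S$. The \'etale hypothesis is never needed, and the outcome is the following (Theorem \ref{main}).

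\begin{maintheorem}
Let $R$ be a regular local ring of residue characteristic $p>0$ and let $R \subset S$ be a module-finite ring extension. Then some $S$-algebra $T$ is faithfully flat over $R$. In particular, every system of parameters of $R$ is a regular sequence on $T$.
\end{maintheorem}

A nonzero torsion free $R$-algebra contains $R$, so this includes the main theorem of \cite{Sh1}. (The conventions there also allow $p$ to be a unit of $R$. In that case $S$ is finite \'etale over $R$, and $T=S$ will do.) The usual reductions give two further theorems of Andr\'e (Corollaries \ref{bigCM} and \ref{summand}).

\begin{corollary}
Conjecture \ref{conj} holds for local rings of positive residue characteristic, and a Noetherian regular domain is a direct summand of each of its module-finite extensions.
\end{corollary}

These statements are known, and only the proof is new. Andr\'e's argument was shortened by Bhatt \cite{Bh} for the direct summand theorem, and by Heitmann and Ma \cite{HM} for big Cohen-Macaulay algebras. Both still use almost purity. The simplest earlier proof we know, and the closest to ours, is in Ma's note \cite{Ma}, which follows an idea of \cite{An2}; see also \cite{Ga} and the report \cite{Do}. It avoids almost purity, but works with perfectoid rings and takes Andr\'e's flatness lemma as an input. The proofs of that lemma rest on perfectoid spaces \cite{An1,Bh}, on prismatic envelopes \cite{BS}, or on the structure theory of perfectoid rings \cite[Section 2.3]{CS}. Here we replace that input by one observation: written in Witt coordinates and reduced modulo $(t_1,\ldots,t_d)$, the equation $f([Z])=\xi Y$ is a triangular system of monic polynomials.

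Several ideas are borrowed. Proposition \ref{roots} is a weak form of the flatness lemma as formulated in \cite[Theorem 7.14]{BS}, and dividing by $\xi$ in a universal way is the idea behind the prismatic envelopes used there. The localized countable product in Proposition \ref{zerodivisors} is Gabber's device \cite{Ga}. The maximality argument in Theorem \ref{main} parallels Dietz's result that minimal seeds in characteristic $p$ are domains \cite[Proposition 7.2]{Di}. The ring $C^\sharp$ is the familiar untilt, which goes back to Fontaine. The plan of modifying an algebra in characteristic $p$ and then untilting it appears in \cite{Sh2} and \cite{An2}. We prove everything that we take from these works.

\section{Notation and standard facts}

Rings are commutative with $1$, and $p$ is a fixed prime. Local rings are Noetherian unless called quasilocal. A regular sequence on a ring is required to generate a proper ideal. An algebra $T$ over a local ring is \textit{big Cohen-Macaulay} if some system of parameters is regular on $T$, and is \textit{balanced} if all of them are. Thus a faithfully flat algebra over a regular local ring is balanced big Cohen-Macaulay.

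For a finite sequence $\mathbf{y}=y_1,\ldots,y_d$ in a ring $P$, the first Koszul homology $H_1(\mathbf{y};P)$ is the module of relations $\sum a_iy_i=0$ modulo the span of the trivial relations $y_jy_i-y_iy_j=0$. It vanishes when $\mathbf{y}$ is a regular sequence, and it is unchanged when $\mathbf{y}$ is multiplied by an invertible matrix. It commutes with products, localizations and direct limits. If $\mathbf{y}$ is a regular system of parameters of a regular local ring $(Q,\fq,k)$ and $P$ is a $Q$-algebra, then $H_1(\mathbf{y};P)=\Tor_1^Q(k,P)$. See \cite[Section 1.6]{BH}.

\begin{definition}
An algebra $P$ over a regular local ring $(Q,\fq,k)$ is \textit{preflat} if $\fq P \ne P$ and $\Tor_1^Q(k,P)=0$.
\end{definition}

A direct limit of preflat algebras is preflat.

An $\mathbf{F}_p$-algebra is \textit{perfect} if its Frobenius map is bijective. For any $\mathbf{F}_p$-algebra $C$, we write $C_{\perf}$ for the direct limit of $C \to C \to \cdots$ along Frobenius. It is the universal perfect $C$-algebra.

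We use the following properties of the ring $\W(C)$ of $p$-typical Witt vectors \cite[Chapter II, \S 6]{Se}. Its elements are sequences $(y_0,y_1,\ldots)$ in $C$, and a ring map $C \to C'$ induces a ring map $\W(C) \to \W(C')$ coordinatewise. The zeroth coordinate is a ring map $\W(C) \to C$, and $u \mapsto [u]=(u,0,0,\ldots)$ is multiplicative. For every $\mathbf{F}_p$-algebra $C$, perfect or not,
\begin{equation}
\label{timesp}
p\cdot(y_0,y_1,y_2,\ldots)=(0,y_0^p,y_1^p,\ldots).
\end{equation}
If $C$ is perfect, then $\W(C)$ is $p$-torsion free and $p$-adically complete, and $\W(C)/p\W(C)=C$.

\section{Preliminaries on flatness and Witt vectors}

We begin with two standard lemmas. The first produces preflat algebras. The second, a variant of a result of Bartijn and Strooker \cite{BaSt}, makes them flat.

\begin{lemma}
\label{koszul}
Let $\mathbf{y}$ and $\mathbf{e}$ be finite sequences in a ring $P$. If $H_1(\mathbf{y},\mathbf{e};P)=0$, then $H_1(\mathbf{y};P/(\mathbf{e}))=0$.
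\end{lemma}

\begin{proof}
A relation on $\mathbf{y}$ in $P/(\mathbf{e})$ lifts to a relation on $\mathbf{y},\mathbf{e}$ in $P$. Write the lift as a combination of trivial relations, and reduce the coefficients of the $y_i$ modulo $(\mathbf{e})$.
\end{proof}

\begin{lemma}
\label{completion}
If $P$ is a preflat algebra over a regular local ring $(Q,\fq,k)$, then its $\fq$-adic completion $\widehat{P}$ is faithfully flat over $Q$.
\end{lemma}

\begin{proof}
Lift a $k$-basis of $P/\fq P$ to obtain a map $F \to P$ from a nonzero free $Q$-module. An exact sequence $0 \to L' \to L \to k \to 0$ stays exact after tensoring with $F$ or with $P$. By induction on length, $L \otimes F \to L \otimes P$ is therefore bijective for every $L$ of finite length. Hence $\widehat{P} \cong \widehat{F}$.

Since $L \otimes F$ is a direct sum of copies of $L$, the Artin-Rees lemma shows that $L \mapsto (L \otimes F)^{\wedge}$ is exact on finitely generated modules. Using finite presentations, we can identify this functor with $L \mapsto L \otimes \widehat{F}$. So $\widehat{F}$ is flat and $k \otimes \widehat{F}=F/\fq F \ne 0$.
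\end{proof}

From here through Proposition \ref{zerodivisors}, let $(R,\fm,k)$ be a complete regular local ring with $k$ perfect of characteristic $p$. Fix a regular system of parameters $\mathbf{x}=x_1,\ldots,x_d$. Cohen's theory \cite[\S 29]{Mat} gives a surjection $\W(k)[[t_1,\ldots,t_d]] \to R$ with $t_i \mapsto x_i$. As $p \in \fm$, its kernel contains an element
\begin{equation}
\label{xi}
\xi=p-\sum_{i=1}^d a_it_i, \qquad a_i \in \W(k)[[t_1,\ldots,t_d]].
\end{equation}
The elements $\xi,t_1,\ldots,t_d$ form a regular system of parameters. So the quotient by $\xi$ is a domain of dimension $d$, and it follows that $R=\W(k)[[t_1,\ldots,t_d]]/(\xi)$.

Put
$$
A=k[[t_1,\ldots,t_d]], \qquad \mathbf{t}=t_1,\ldots,t_d, \qquad \fn=(\mathbf{t})A.
$$
Each $[t_i]$ is nilpotent in $\W(A/\fn^N)$, so substituting $[t_i]$ for $t_i$ defines a $\W(k)$-algebra map
$$
\W(k)[[t_1,\ldots,t_d]] \to \varprojlim_N \W(A/\fn^N)=\W(A).
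$$
We denote the image of $\xi$ again by $\xi$. By \eqref{xi},
\begin{equation}
\label{fibre}
\xi \mapsto p \quad \text{under} \quad \W(A) \to \W(A/\fn)=\W(k).
\end{equation}
In particular, the zeroth coordinate $\xi_0$ lies in $\fn$.

\begin{definition}
An $A$-algebra $C$ is \textit{admissible} if it is perfect, faithfully flat over $A$, and satisfies $\bigcap_N \fn^NC=0$. For such $C$ we set
$$
C^\sharp=\W(C)/\xi\W(C),
$$
and for $u \in C$ we write $u^\sharp \in C^\sharp$ for the class of $[u]$.
\end{definition}

Then $C^\sharp$ is an $R$-algebra in which $x_i=t_i^\sharp$, and $(uv)^\sharp=u^\sharp v^\sharp$. An $A$-algebra map $C \to D$ induces an $R$-algebra map $C^\sharp \to D^\sharp$ compatible with $u \mapsto u^\sharp$.

\begin{lemma}
\label{admissible}
Every preflat $A$-algebra $P$ maps to an admissible one. In particular, admissible algebras exist.
\end{lemma}

\begin{proof}
By Lemma \ref{completion} we may assume that $P$ is faithfully flat. In the $e$-th term of the system defining $P_{\perf}$, the sequence $\mathbf{t}$ becomes $t_1^{p^e},\ldots,t_d^{p^e}$, which is regular on $P$. So $\mathbf{t}$ is regular on $P_{\perf}$. The $\fn$-adic completion $C$ of $P_{\perf}$ is separated, and is faithfully flat by Lemma \ref{completion}. The Frobenius automorphism of $P_{\perf}$ carries the ideal $(t_1^{p^e},\ldots,t_d^{p^e})$ onto $(t_1^{p^{e+1}},\ldots,t_d^{p^{e+1}})$. It is thus an $\fn$-adic homeomorphism, and $C$ is perfect.
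\end{proof}

\begin{lemma}
\label{sharp}
Let $C$ be admissible.
\begin{enumerate}
\item[$\mathrm{(i)}$]
The $\fm$-adic completion of $C^\sharp$ is faithfully flat over $R$. In particular, $R \to C^\sharp$ is injective.

\item[$\mathrm{(ii)}$]
If $u \in C$ and $u^\sharp=0$, then $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): The sequence $p,[t_1],\ldots,[t_d]$ is regular on $\W(C)$, with quotient $C/\fn C$. By \eqref{xi}, it differs from $[t_1],\ldots,[t_d],\xi$ by an invertible matrix. Hence $C^\sharp/\fm C^\sharp=C/\fn C \ne 0$, and $H_1(\mathbf{x};C^\sharp)=0$ by Lemma \ref{koszul}. Now apply Lemma \ref{completion}.

(ii): The map $A \to C$ factors through $A_{\perf}$, which is quasilocal with residue field $k$. Write $\xi=[\xi_0]+pw$ in $\W(A_{\perf})$. By \eqref{fibre}, $w$ maps to $1$ in $\W(k)$. So $w$ is a unit modulo $p$, and therefore a unit.

Suppose that $[u]=\xi y$ in $\W(C)$, and write $y=[v]+py'$. Then
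$$
[u]=[\xi_0v]+p\,(w[v]+\xi y').
$$
Reducing modulo $p$ gives $u=\xi_0v$. Cancelling $[u]$ and then $p$ gives $w[v]+\xi y'=0$, so that $v^\sharp=0$. We may repeat the argument with $v$ in place of $u$, and we find $u \in \bigcap_N \xi_0^NC \subset \bigcap_N \fn^NC=0$.
\end{proof}

\section{Witt vector equations and big Cohen-Macaulay algebras}

We now prove the two facts announced in the introduction. An \textit{admissible $C$-algebra} means a $C$-algebra that is admissible over $A$; the structure map need not be injective.

\begin{proposition}
\label{roots}
Let $C$ be admissible and let $f \in C^\sharp[X]$ be monic of positive degree. Then there are an admissible $C$-algebra $D$ and an element $z \in D$ such that $f(z^\sharp)=0$ in $D^\sharp$.
\end{proposition}

\begin{proof}
Lift $f$ to a monic polynomial over $\W(C)$, still called $f$. Consider the polynomial ring $P=C[Z,Y_0,Y_1,\ldots]$ and the Witt vector $Y=(Y_0,Y_1,\ldots)$. In $\W(P)$, write
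$$
f([Z])=(f_0,f_1,\ldots), \qquad \xi Y=(g_0,g_1,\ldots),
$$
and put $E_j=f_j-g_j \in P$. Since $f([Z]) \in \W(C[Z])$, every $f_j$ lies in $C[Z]$. Since the zeroth coordinate is a ring map, $f_0$ is monic of positive degree.

By \eqref{fibre} and \eqref{timesp}, the image of $\xi Y$ in $\W(P/\fn P)$ is $pY=(0,Y_0^p,Y_1^p,\ldots)$. The images of $E_0,E_1,E_2,\ldots$ in $P/\fn P=(C/\fn C)[Z,Y_0,Y_1,\ldots]$ are therefore
$$
f_0(Z), \quad f_1(Z)-Y_0^p, \quad f_2(Z)-Y_1^p, \quad \ldots
$$
Up to sign, each of these is monic of positive degree in a variable that does not occur in the preceding ones. As $\mathbf{t}$ is regular on $P$, it follows that $\mathbf{t},E_0,\ldots,E_j$ is a regular sequence on $P$ for every $j$.

By Lemma \ref{koszul}, the $A$-algebras $P/(E_0,\ldots,E_j)$ are preflat, and so is their direct limit $P/(E_0,E_1,\ldots)$. Lemma \ref{admissible} maps this limit to an admissible algebra $D$. Let $z \in D$ and $y \in \W(D)$ be the images of $Z$ and $Y$. Then $f([z])$ and $\xi y$ have the same coordinates, so $f(z^\sharp)=0$.
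\end{proof}

\begin{proposition}
\label{zerodivisors}
Let $C$ be admissible and let $a,b \in C^\sharp$ satisfy $ab=0$. Then there is an admissible $C$-algebra $D$ such that $a$ or $b$ maps to zero in $D^\sharp$.
\end{proposition}

\begin{proof}
After applying Proposition \ref{roots} to $X-a$ and then to $X-b$, we may assume that $a=u^\sharp$ and $b=v^\sharp$ with $u,v \in C$. Lemma \ref{sharp}(ii) gives $uv=0$. If $u=0$, take $D=C$. Otherwise, choose $N \ge 1$ with $u \notin \fn^NC$, and set
$$
\varepsilon=(u,u^{1/p},u^{1/p^2},\ldots) \in \prod_{e \in \N} C, \qquad P=\Big(\prod_{e \in \N} C\Big)\Big[\frac{1}{\varepsilon}\Big].
$$
View $P$ as a $C$-algebra through the diagonal. For every $e$ we have $u^{1/p^e}v=(uv^{p^e})^{1/p^e}=0$. Thus $\varepsilon v=0$, and $v$ maps to zero in $P$.

We check that $P$ is preflat. Koszul homology commutes with products and localization, so $H_1(\mathbf{t};P)=0$. If $\fn P=P$, then $\varepsilon^r \in \fn\prod_e C$ for some $r \ge 1$, and hence $u^{r/p^e} \in \fn C$ for all $e$. When $p^e \ge rN$, the element $u$ is a multiple of $(u^{r/p^e})^N \in \fn^NC$, contrary to the choice of $N$.

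By Lemma \ref{admissible}, $P$ maps to an admissible algebra $D$, and $b=v^\sharp$ vanishes in $D^\sharp$.
\end{proof}

The main theorem follows by combining the two propositions.

\begin{theorem}
\label{main}
Let $(R,\fm,k)$ be a regular local ring of residue characteristic $p>0$ and let $R \subset S$ be a module-finite ring extension. Then some $S$-algebra $T$ is faithfully flat over $R$. In particular, $T$ is a balanced big Cohen-Macaulay $R$-algebra.
\end{theorem}

\begin{proof}
There is a flat local map from $R$ to a complete local ring $R'$ such that $R'/\fm R'$ is an algebraic closure of $k$ \cite[Chapter 0, 10.3.1]{EGA}. The ring $R'$ is regular, since its maximal ideal is generated by a regular sequence. It is enough to treat $R' \subset R' \otimes_R S$, so we may assume that $R$ is complete and $k$ is perfect. Dividing $S$ by a prime lying over $(0)$, we may also assume that $S$ is a domain. Write $S=R[s_1,\ldots,s_m]$, and choose a monic $f \in R[X]$ of degree $n \ge 1$ vanishing at every $s_i$.

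Consider the pairs $(C,\mathbf{b})$, where $C$ is admissible and $\mathbf{b}=(b_1,\ldots,b_n) \in (C^\sharp)^n$ satisfies
\begin{equation}
\label{split}
f=(X-b_1)\cdots(X-b_n) \quad \text{in } C^\sharp[X].
\end{equation}
Such pairs exist: start with any admissible algebra and use Proposition \ref{roots} to split off one linear factor at a time. Since $R[X_1,\ldots,X_n]$ is Noetherian, we can choose a pair for which the ideal
$$
I=\{g \in R[X_1,\ldots,X_n] \mid g(\mathbf{b})=0\}
$$
is maximal among the ideals arising in this way. By Lemma \ref{sharp}(i), $I \cap R=0$.

We claim that $I$ is prime. Let $gh \in I$. Proposition \ref{zerodivisors} gives an admissible $C$-algebra $D$ such that $g(\mathbf{b})$ or $h(\mathbf{b})$ vanishes in $D^\sharp$. Then $D$ and the image of $\mathbf{b}$ form another pair, whose ideal contains $I$ and one of $g,h$. By maximality, $g \in I$ or $h \in I$.

Thus $B=R[b_1,\ldots,b_n] \subset C^\sharp$ is a domain containing $R$. As $\Frac(S)$ is algebraic over $\Frac(R)$, there is an $R$-algebra embedding of $S$ into an algebraic closure of $\Frac(B)$. It sends each $s_i$ to a root of $f$, which by \eqref{split} is one of the $b_j$. We obtain an $R$-algebra map $S \to B \subset C^\sharp$. By Lemma \ref{sharp}(i), we may take $T$ to be the $\fm$-adic completion of $C^\sharp$.
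\end{proof}

We end with the standard deductions of the two corollaries. The first also covers the remark in \cite{Sh1} that, when $S$ is local, all systems of parameters of $S$ can be made regular.

\begin{corollary}
\label{bigCM}
Every local ring $S$ of residue characteristic $p>0$ has a balanced big Cohen-Macaulay algebra.
\end{corollary}

\begin{proof}
Let $S'$ be a quotient of $\widehat{S}$ by a prime ideal with $\dim S'=\dim S$. Systems of parameters of $S$ map to systems of parameters of $S'$, so it suffices to treat $S'$. This complete local domain is module-finite over a regular local subring \cite[Theorem 29.4]{Mat}, and Theorem \ref{main} gives a big Cohen-Macaulay $S'$-algebra. Its completion at the maximal ideal of $S'$ is balanced, as is true for every big Cohen-Macaulay module \cite[Corollary 8.5.3]{BH}.
\end{proof}

\begin{corollary}
\label{summand}
If $R$ is a Noetherian regular domain and $R \subset S$ is module-finite, then $R$ is a direct summand of the $R$-module $S$.
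\end{corollary}

\begin{proof}
Splitting can be checked at the maximal ideals, so let $R$ be local. If $R$ contains $\mathbf{Q}$, divide $S$ by a prime lying over $(0)$ and use the normalized trace. Otherwise, take $T$ as in Theorem \ref{main}. The faithfully flat map $R \to T$ is pure, and hence so is $R \to S$. A pure injection with finitely presented cokernel splits \cite[Theorem 7.14]{Mat}.
\end{proof}

\end{document}
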